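# The Néron–Ogg–Shafarevich criterion for K3 surfaces in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a K3 surface over a Henselian discretely valued field of residue characteristic $p>0$ has potentially good reduction if and only if inertia acts on its second $\ell$-adic cohomology through a finite quotient. There is no restriction on $p$ or on the degree, and semistable reduction is not assumed. In particular, K3 surfaces with complex multiplication have potentially good reduction at every prime.

## 1. Introduction

Let $\mathcal O_K$ be a Henselian discrete valuation ring with fraction field $K$ and residue characteristic $p>0$, and let $\ell\ne p$ be a prime. A K3 surface $X/K$ has *good reduction* if it is the generic fibre of a smooth proper algebraic space over $\mathcal O_K$. In that case $H^2(X_{\bar K},\mathbb Q_\ell)$ is unramified. The good reduction conjecture (see [BY, §1.1]) asserts the converse, up to a finite extension of $K$.

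**Previous results.** In residue characteristic zero the analogous statement follows from the work of Kulikov and Persson–Pinkham. For $p>0$, the best general results I know are the following.

* Matsumoto [Mat], building on Maulik [Mau], proved the conjecture when $X$ has an ample class $\xi$ with $p>\xi^2+4$.
* Liedtke–Matsumoto [LM] and Chiarellotto–Lazda–Liedtke [CLL] proved refined criteria. These assume that a semistable model with trivial canonical bundle exists after a finite extension.
* Bragg–Yang [BY, Theorem 8.10] treated mixed characteristic when **$p>2$ and $X$ has a line bundle of degree prime to $p$**, assuming a Hecke orbit conjecture. D'Addezio–van Hoften [DvH] then proved that conjecture for $p>2$.

There are also results for special classes, such as Kummer and supersingular surfaces. For a surface of Picard rank one and degree $2d$ over a number field, the results above leave open every prime dividing $2d$. We prove the conjecture in full, in both mixed and equal characteristic.

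**Theorem A.** *A K3 surface $X$ over $K$ has good reduction over a finite extension of $K$ if and only if inertia acts on $H^2(X_{\bar K},\mathbb Q_\ell)$ through a finite quotient.*

**Corollary B.**

1. *Suppose $K$ has characteristic $0$ and perfect residue field. Then $H^2(X_{\bar K},\mathbb Q_\ell)$ is unramified if and only if $X$ has good reduction over a finite unramified extension.*
2. *If moreover $K$ is complete, then $X$ has potentially good reduction if and only if $H^2(X_{\bar K},\mathbb Q_p)$ is potentially crystalline.*
3. *A K3 surface with complex multiplication over a number field has potentially good reduction at every finite place.*

These results follow from the surjectivity of an integral period map for all $p$ and all degrees (Theorem 8.1). We make no claim about semistable reduction when the monodromy is infinite.

**Method.** The starting point is the method of Jang [Ja], which rests on [NO] and [LiM]: lift to characteristic zero together with divisor classes, apply the complex Torelli theorem, and specialize back.

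Here the whole Néron–Severi group cannot always be lifted. The reduction may be supersingular, and a primitive polarization may become divisible by $p$. We show that *one* further class can always be lifted, on any prescribed branch of the moduli space (§4). We use this twice: to lift a generic polarization (§5), and to pass from any degree to degree four (§7).

The plan of showing that the bad locus is closed and Hecke-stable, using twisted sheaves as in [Hu], is due to Bragg–Yang. We add three ingredients:

* an extension of the period map across the locus where the polarization is divisible by $p$ (§3);
* a short argument, in the spirit of Chai [Ch] and Oort [Oo], that replaces the Hecke orbit conjecture (§5);
* a treatment of quartics in every characteristic (§6), inspired by Looijenga's comparison of invariants and automorphic forms [Lo].

## 2. Set-up and quoted results

### Conventions

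Put $k=\bar{\mathbb F}_p$ and $W=W(k)$. Identify an algebraic closure of $W[1/p]$ with $\mathbb C$, and let $\bar W\subset\mathbb C$ be the integral closure of $W$. A *lift* of a $k$-point is a $\bar W$-point reducing to it. Galois representations attached to $\mathbb C$-points are taken over a sufficiently large finite extension of $W[1/p]$. A complex K3 surface is *good* if it has a smooth proper model over $\bar W$. RDP means rational double point.

We use the following standard fact.

**(O)** Let $T'\to T$ be a locally quasi-finite morphism of locally Noetherian schemes. Suppose $T$ is normal and every component of $T'$ dominates a component of $T$. Then the morphism is universally open (EGA IV, 14.4.4). Consequently, a point of $T$ with values in a Henselian discrete valuation ring lifts to $T'$ after a finite extension, through any given point above its closed point.

### Lattices

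On $H^2$ we use the form $(a,b)=-a\cdot b$. Fix $d\ge1$. Let $\Lambda=E_8^2\oplus\mathbb U^3$, and let $e_1,e_2$ be the standard basis of the last hyperbolic plane. Put
$$\xi=e_1-de_2,\qquad v_1=e_1+de_2,\qquad L=\xi^\perp=E_8^2\oplus\mathbb U^2\oplus\mathbb Zv_1 .$$
Embed $L$ in
$$\tilde L=E_8^2\oplus\mathbb U^2\oplus\langle v_1,v_2\rangle,\qquad (v_1,v_1)=2d,\quad (v_1,v_2)=1,\quad (v_2,v_2)=2p .$$
This lattice has signature $(20,2)$ and determinant $m=4dp-1$, which is prime to $p$. The orthogonal complement of $L$ is spanned by $\lambda=v_1-2dv_2$, and $(\lambda,\lambda)=2dm$.

Let $t\in p\mathbb Z_p$ solve $dt^2+t+p=0$, and put $u=(1+2dt)^{-1}$. Sending $e_2$ to $u(tv_1+v_2)$ defines an isometry
$$\iota:\Lambda\otimes\mathbb Z_p\xrightarrow{\ \sim\ }\tilde L\otimes\mathbb Z_p,\qquad \iota|_L=\mathrm{id},\quad \iota(\xi)=u\lambda. \tag{2.1}$$

### Shimura varieties

Let $G=\mathrm{GSpin}(L_{\mathbb Q})$ and $\mathsf K_0=G(\mathbb A_f)\cap \mathrm{Cl}(L\otimes\hat{\mathbb Z})^\times$. The group $\mathsf K_0$ acts on the completions of $\Lambda$ and $\tilde L$, fixing $\xi$ and $\lambda$, and $\iota$ is equivariant. Let $\mathsf K\subset\mathsf K_0$ be a sufficiently small principal congruence subgroup of level prime to $p$. Let $\Sigma$ be the set of primes dividing $2pdm$ or the level.

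Let $\tilde S/\mathbb Z_{(p)}$ be the integral canonical model for $\mathrm{GSpin}(\tilde L)$ at the corresponding level. Let $S$ be the normalization of $\tilde S$ in the Shimura variety $\mathrm{Sh}_{\mathsf K}(G)$. It is normal and flat of relative dimension $19$. We write $\Lambda_\ell$ and $\tilde L_\ell$ for the resulting local systems on $S[1/\ell]$.

A point $y\in S(\mathbb C)$ gives a Hodge structure $\Lambda_y$. It is the $H^2$ of a K3 surface $Y_y$, unique up to isomorphism, on which we may take $\xi$ to be nef.

The next two statements hold for every $p$. See [MP2], [KM], [AGHM, §4], and, for the last assertion of (F2), also [MP1, §6].

**(F1)** The scheme $\tilde S$ is smooth of relative dimension $20$. It carries the Kuga–Satake abelian scheme $A$, whose Tate modules are given by left multiplication on $\mathrm{Cl}(\tilde L)$. With Zarhin's principal polarization, $A^\sharp=(A\times A^\vee)^4$ defines a finite morphism to the coarse Siegel space $\mathsf A_g$.

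There is a self-dual $F$-crystal $(\tilde L_{\rm cris},\varphi)$ with Hodge numbers $1,20,1$ in degrees $-1,0,1$. Its de Rham realization has a filtration $\mathrm{Fil}^1\subset \mathrm{Fil}^0=(\mathrm{Fil}^1)^\perp$. At a geometric point of characteristic $p$, the line $\mathrm{Fil}^1$ is the image of $p\varphi^{-1}$. The Kodaira–Spencer map $T_{\tilde S}\to \mathrm{Hom}(\mathrm{Fil}^1,\mathrm{Fil}^0/\mathrm{Fil}^1)$ is an isomorphism.

Put $\omega=\mathrm{Fil}^1$, and let $\mathcal L$ be the determinant of the Hodge bundle of $A^\sharp$. Suitable positive powers of $\omega$ and $\mathcal L$ are isomorphic, compatibly with the Hodge metrics up to constants.

**(F2)** At a geometric point $x$, the special endomorphisms form a saturated positive definite lattice $\tilde L(x)\subset\mathrm{End}(A_x)$. Over $\mathbb C$ they are the Hodge classes of $\tilde L_x$. Being special is constant in connected families. The locus where a special endomorphism deforms is cut out by one equation. If $x\in \tilde S(k)$ is *supersingular*, meaning that $A_x$ is, then
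$$\tilde L(x)\otimes\mathbb Z_\ell=\tilde L_{\ell,x}\quad(\ell\neq p),\qquad \tilde L(x)\otimes\mathbb Z_p=\tilde L_{{\rm cris},x}^{\varphi=1}.$$

The vector $\lambda$ defines a special endomorphism over $S$. The kernel of $G\to \mathrm{SO}(L_{\mathbb Q})$ consists of scalars. So Grothendieck's monodromy theorem and the criterion for abelian varieties give the following.

**(N)** A point of $S$ over the fraction field of a discrete valuation $\mathbb Z_{(p)}$-algebra extends to the ring if and only if inertia acts on $\Lambda_\ell$ through a finite quotient.

For $\ell\notin\Sigma$, shrinking $\mathsf K_\ell$ gives a pro-étale $\mathsf K_\ell$-torsor $\dot S\to S$ on which $G(\mathbb Q_\ell)$ acts. If $\dot x$ lies over $x$, the image $x'$ of $\dot xg$ is an *$\ell$-Hecke translate* of $x$. There is an $\ell$-power quasi-isogeny $A_x\to A_{x'}$ respecting $\lambda$ and rational special endomorphisms. It replaces the lattice $L_\ell$ by $gL_\ell$ and changes nothing at other primes.

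### Moduli of K3 surfaces

Let $\mathcal M/\mathbb Z_{(p)}$ be the stack of K3 surfaces with a nef class $\xi$ of degree $2d$. **We do not require $\xi$ to be primitive.** This is a Deligne–Mumford stack, locally of finite type; the construction in [Mau, §2] does not use primitivity. It is flat of relative dimension $19$. Indeed, the deformation locus of a nontrivial line bundle on a K3 surface is flat and cut out by one equation [De, 1.6].

**(F3)** ([MP1, §§3, 5]; for $p=2$, [KM] with its erratum and [IIK, §§5–6].) The primitive part of $\mathcal M_{\mathbb Q}$ has a finite étale cover $\mathcal M'$ with a surjective étale period map $\pi:\mathcal M'\to S_{\mathbb Q}$. Complex points of $\mathcal M'$ are triples $(X,\xi,y)$ together with a Hodge isometry $H^2(X,\mathbb Z(1))\cong\Lambda_y$ respecting $\xi$. The map $\pi$ identifies $\Lambda_\ell$ with $H^2(\mathbb Z_\ell(1))$ for every prime $\ell$, and $\omega$ with the Hodge line $H^0(\Omega^2)$.

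The primitive locus of $\mathcal M$ is smooth outside finitely many points of characteristic $p$. Above this smooth primitive locus the period map extends and is quasi-finite, and the identification of $\omega$ with the Hodge line is integral.

**(F4)** If $d=2$, then $\mathsf K_0/\mathsf K$ permutes the irreducible components of $S_k$ transitively. Indeed, $L$ is then a maximal even lattice, so $S_k$ is normal ([AGHM, §4.4], [HM, Proposition 7.1.2]). Its components therefore correspond to those of $S_{\mathbb C}$ [MP3, Corollary 4.1.11]. The complex Shimura variety of level $\mathsf K_0$ is connected.

**(F5)** ([Oo].) The loci of $\mathsf A_{g,k}$ on which the $p$-torsion has a given isomorphism type form a finite stratification. Suppose a family over a smooth $k$-scheme lies in one stratum. Then a power of $\mathcal L$ has a nowhere vanishing section. This section is built from the canonical filtration of the $p$-torsion, so it is compatible with base change and with isomorphisms of the $p$-torsion. In particular, no stratum contains a complete curve.

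**(F6)** ([LM, §4].) Work in mixed characteristic with perfect residue field, and let a K3 surface have a smooth proper model. Any given ample class specializes to a nef class on some smooth proper model. Any two smooth proper models are related by flops, so their special fibres are birational and hence isomorphic.

## 3. Extending the period map

Choose an étale cover $\mathcal V\to\mathcal M$ by a disjoint union of affine schemes of finite type. Let $N$ be the normalization of $\mathcal V$ in $\mathcal V\times_{\mathcal M}\mathcal M'$. It is normal and flat, and it is finite over $\mathcal V$. Its image contains the primitive locus. It carries a family $(X_n,\xi_n)$ and a period map $\pi:N_{\mathbb Q}\to S_{\mathbb Q}$.

Let $\mathbb D$ be Kisin's tensor functor from lattices in crystalline representations to $W$-lattices in isocrystals. For K3 surfaces and abelian varieties with good reduction, it takes étale cohomology to the integral crystalline cohomology of the reduction, compatibly with cup products and Chern classes ([BMS, Theorem 14.6], [IIK, §11]).

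**Lemma 3.1.** *Let $y\in S(\bar W)$ reduce to $x$, and put $H=\mathbb D(\Lambda_{p,y})$.*

1. *The point $x$ is supersingular if and only if $H$ is isoclinic.*
2. *If $Y_y$ has a smooth proper model with special fibre $Y_0$, then the isomorphism class of $A_x[p^\infty]$ depends only on the surface $Y_0$. In particular, it does not depend on $d$ or $y$.*

*Proof.* By (2.1), $\Lambda_{p,y}\cong\tilde L_{p,y}$ as Galois modules with pairings. This module is crystalline because it lies in $\mathrm{End}(T_pA_y)$. The underlying lattice is $\mathbb U^{11}\otimes\mathbb Z_p$, so its Clifford algebra is $\mathrm{End}(E)$ with $E$ free of rank $2^{11}$.

Galois acts on $T_pA_y$ by left multiplication. Hence $T_pA_y\cong E^{\oplus 2^{11}}$ as Galois modules, and Clifford multiplication $\Lambda_{p,y}\otimes E\to E$ is equivariant. Applying $\mathbb D$ makes $\mathbb D(E)$ a module of rank $2^{11}$ over the matrix algebra $\mathrm{Cl}(H)$, compatibly with Frobenius. Thus $\mathrm{End}(\mathbb D(E))=\mathrm{Cl}(H)$, which proves (1).

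Such a module is unique up to isomorphism. Its Frobenius is determined by that of $H$ up to a scalar $c\in W[1/p]^\times$. The valuation of the determinant of Frobenius is fixed, because $A_x[p^\infty]$ has dimension equal to half its height. So $c$ is a unit. Every unit of $W$ has the form $\sigma(b)/b$, so $c$ does not affect the isomorphism class.

Therefore $H$, with its Frobenius and pairing, determines $A_x[p^\infty]$. In case (2) we have $H\cong H^2_{\rm cris}(Y_0/W)(1)$. ∎

**Theorem 3.2.** *The period map extends to a locally quasi-finite, universally open morphism $\pi:N\to S$.*

*Proof. Extension.* Let $\Gamma\subset N\times S$ be the closure of the graph. The local system $H^2(\mathbb Z_\ell(1))$ is defined on all of $N$. By (N) and the valuative criterion at the generic points of $\Gamma$, the map $\Gamma\to N$ is proper.

Let $n\in N(k)$. Since $\Gamma$ is flat, each $k$-point of the fibre $\Gamma_n$ lifts to $\Gamma(\bar W)$. By Lemma 3.1, the groups $A_x[p^\infty]$ for $x\in\Gamma_n(k)$ are all isomorphic. Since $\Gamma_n$ is proper, it is finite by (F5). So $\Gamma\to N$ is finite and birational. It is an isomorphism because $N$ is normal. By normality, the identification of $\ell$-adic local systems also extends over $N$ for $\ell\ne p$.

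*Quasi-finiteness.* Suppose $\pi$ contracts a nonconstant map $C\to N_k$ from a smooth connected curve. We freely shrink $C$ and replace it by finite covers. Write $\xi=a\xi'$ on $C$, with $\xi'$ primitive of degree $2d'$ on every fibre. Let $N',S',A'$ be the objects attached to $d'$. We may assume that $(X,\xi')$ defines a map $C\to N'$ landing above the smooth primitive locus. This map is nonconstant, so $C\to S'$ is nonconstant by (F3).

Because $\pi(C)$ is a point, $H^2(X_c,\mathbb Z_\ell(1))$ has trivial monodromy on $C$. So $T_\ell A'$ has monodromy in $\{\pm1\}$, and we may assume it is trivial. By the Lang–Néron theorem there is an isogeny $B\times C\to A'_C$, with $B$ an abelian variety over $k$.

By Lemma 3.1, applied in degrees $2d$ and $2d'$, all the groups $A'_c[p^\infty]$ are isomorphic to $\mathcal G=A_{\pi(C)}[p^\infty]$. The kernels of the maps $B\to A'_c$ are killed by a fixed integer, say $p^rb$ with $p\nmid b$. Their prime-to-$p$ parts range over a finite set. Their $p$-parts are determined by elements of the finite group $\mathrm{Hom}(B[p^\infty],\mathcal G)/p^r$.

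So the $A'_c$ fall into finitely many isomorphism classes. An abelian variety has finitely many principal polarizations up to isomorphism, and $S'\to\mathsf A_g$ is finite. Hence $C\to S'$ is constant, a contradiction.

Universal openness follows from (O). ∎

Put $U=\pi(N)$. This is an open subset of $S$ containing $S_{\mathbb Q}$.

**Proposition 3.3.** *Let $y\in S(\bar W)$ reduce to $x$. Then $Y_y$ is good if and only if $x\in U$.*

*Proof.* If $x\in U$, then $y$ lifts to $N(\bar W)$ by (O), so $Y_y$ is good.

Conversely, suppose $Y_y$ is good, and let $D$ be an ample class on it. For each $j>0$, (F6) gives a smooth model on which $j\xi+D$ specializes to a nef class. Suppose an irreducible curve $C$ on its special fibre has $\xi\cdot C<0$. Then $C^2=-2$ and $\xi\cdot C\le-1$. Cauchy–Schwarz in the definite space $\xi^\perp$ gives $|D\cdot C|\le c\,|\xi\cdot C|$, where $c$ depends only on $\xi^2$, $\xi\cdot D$ and $D^2$. For $j>c$ this contradicts nefness.

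So $\xi$ is nef on both fibres of some smooth model. This model is a $\bar W$-point of $\mathcal M$, and it lifts to $\mathcal V$. Together with $y$ it defines a point of $N(\bar W)$ mapping to $y$. ∎

Thus, to prove that $x\in U$, we may choose whichever lift of $x$ is convenient.

## 4. Lifting with one more class

**Proposition 4.1.**

1. *Let $n\in N(k)$ and $h\in \mathrm{Pic}(X_n)$. Then $n$ has a lift to which a positive multiple of $h$ extends.*
2. *Let $x\in S(k)$ and $f\in\tilde L(x)\smallsetminus\mathbb Q\lambda$. Then $x$ has a lift to which $f$ extends.*

The proof uses the tangent space computation behind Néron–Severi preserving liftings; compare [Og, §§1–2] and [LiM, §4].

*Proof.* In (1) we may assume $h\notin\mathbb Q\xi$. Let $R$ be the completed local ring of $N_W$, respectively $S_W$, at the given point. It is a normal domain of dimension $20$. The class deforms over $R/(a)$ for one element $a$ of the maximal ideal. If $(R/(a))[1/p]\ne0$, we obtain the required lift.

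Otherwise a minimal prime of $(a)$ is also a minimal prime of $(p)$. Then, at the geometric generic point of some component of the special fibre, the Picard lattice (respectively the lattice of special endomorphisms) has rank at least two. We show that this is impossible.

Let $T$ be the smooth locus of the reduced image of that component in $\mathcal V_k$, respectively $\tilde S_k$. It has dimension $19$. Let $H$ be $H^2_{\rm cris}(1)$, respectively $\tilde L_{\rm cris}$, at its geometric generic point. In both cases we index the filtration as in (F1), and $\mathrm{Fil}^1\subset H/pH$ is the image of $p\varphi^{-1}H$. For K3 surfaces this is Mazur's theorem.

Choose a basis $f_1,f_2$ of a saturated rank two sublattice of classes. After replacing $T$ by an étale $T$-scheme, these classes are defined over $T$. Their de Rham realizations are horizontal sections of $\mathrm{Fil}^0$. They are linearly independent over $\mathbb F_p$ in $H/pH$, by [De, 1.4] in the first case and by Dieudonné theory in the second.

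The Kodaira–Spencer image in $\mathrm{Fil}^0/\mathrm{Fil}^1$ has rank $19$. Differentiating $(f_i,\mathrm{Fil}^1)=0$ shows that it is orthogonal to $f_1$ and $f_2$. Since $\mathrm{Fil}^0/\mathrm{Fil}^1$ is self-dual of rank $20$, the $f_i$ are linearly dependent modulo $\mathrm{Fil}^1$.

We claim that their span in $H/pH$ contains $\mathrm{Fil}^1$. This is clear if they are independent in $H/pH$. If not, then $f_1-bf_2\in pH$ for a Witt vector $b$ whose residue is not in $\mathbb F_p$. Applying $\varphi^{-1}$ and subtracting gives
$$(b-\sigma^{-1}b)f_2\in pH+p\varphi^{-1}H .$$
The coefficient is a unit, so $f_2$ spans $\mathrm{Fil}^1$. This proves the claim.

Over the function field of $T$, the span of $f_1,f_2$ is stable under the connection, has rank at most two, and contains $\mathrm{Fil}^1$. So the Kodaira–Spencer map has rank at most one, a contradiction. ∎

## 5. Hecke translates

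Fix a prime $\ell\notin\Sigma$.

**Proposition 5.1.** *Every $\ell$-Hecke translate of a point $x\in U(k)$ lies in $U$.*

*Proof.* Two self-dual lattices are *$\ell$-neighbours* if their intersection has index $\ell$ in each. The group $G(\mathbb Q_\ell)$ acts transitively on the self-dual lattices of $L\otimes\mathbb Q_\ell$, and any two of them are joined by a chain of neighbours. So it suffices to treat a translate $x'$ for which $gL_\ell$ equals $L_\ell$ or is a neighbour of it.

Write $x=\pi(n)$. Choose an ample class $h$ on $X_n$ that is orthogonal to no nonzero $D\in\mathrm{Pic}(X_n)$ with $D^2\ge-2\ell^4$. This is possible because the corresponding walls are locally finite. By Proposition 4.1, after replacing $h$ by a multiple, $n$ lifts to a smooth projective family $(\mathcal Y,h)$ over a finite extension $\mathcal O$ of $W$.

Let $y$ be its period point, and let $y'$ be the corresponding lift of $x'$. By Proposition 3.3 it suffices to show that $Y_{y'}$ is good. If $gL_\ell=L_\ell$, then $Y_{y'}\cong Y_y$. Otherwise Kneser's description of neighbours gives
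$$\Lambda_{y'}=\{z\in\Lambda_y:\ z\cdot b\equiv0 \bmod \ell\}+\mathbb Z\,b/\ell \tag{5.1}$$
for some $b\in\Lambda_y\smallsetminus\ell\Lambda_y$ with $b^2\equiv0\bmod 2\ell^2$.

By smooth and proper base change, $b\bmod\ell$ defines a $\mu_\ell$-gerbe on $\mathcal Y$ that is nontrivial on both geometric fibres. Consider torsion-free twisted sheaves with Mukai vector $v=(\ell,0,0)$, where Chern classes are computed rationally on the gerbe. Such sheaves have trivial determinant.

*Every slope-semistable such sheaf on a geometric fibre is slope-stable.* Suppose not. Let $F_i$ be its torsion-free stable factors, with Mukai vectors $(r_i,c_i,s_i)$ and $0<r_i<\ell$. We have $c_i\cdot h=0$, so $c_i^2\le0$. We also have $\sum s_i=0$. Riemann–Roch and Serre duality give $c_i^2-2r_is_i\ge-2$. Hence
$$\sum_i \frac{-c_i^2}{r_i}\le\sum_i \frac{2}{r_i}\le2\ell .$$
So the integral class $\ell c_i$ has square at least $-2\ell^4$, and it vanishes by the choice of $h$. Then $\det F_i$ is a line bundle on the gerbe, of weight prime to $\ell$, whose $\ell$-th power is trivial. This trivializes the gerbe, a contradiction.

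By boundedness and Langton's theorem for twisted sheaves ([Li, §2.3], [La]), these sheaves have a proper moduli space $\mathcal Y'$ over $\mathcal O$. It is smooth over $\mathcal O$. Indeed, the trace $\mathrm{Ext}^2(F,F)\to H^2(\mathcal O)$ is an isomorphism for stable $F$. It takes the obstruction to deforming $F$ to the obstruction to deforming $\det F$, which is zero.

Put $B=b/\ell$. Up to the sign of $B$, the twisted Mukai lattice of the complex fibre is $e^{-B}H^*(Y_y,\mathbb Z)$. The vector $v$ is primitive and isotropic in it, since $e^Bv=(\ell,b,b^2/2\ell)$. By Yoshioka [Yo, Theorems 3.16 and 3.19], $\mathcal Y'_{\mathbb C}$ is a K3 surface whose $H^2$ is Hodge isometric to $v^\perp/\mathbb Zv$.

The lattice $v^\perp$ consists of the vectors $(r,c,0)$ with
$$r\in\mathbb Z,\qquad c+rB\in\Lambda_y,\qquad c\cdot B+rB^2/2\in\mathbb Z .$$
The map $(r,c,0)\mapsto c$ therefore identifies $v^\perp/\mathbb Zv$ with (5.1). By the Torelli theorem $\mathcal Y'_{\mathbb C}\cong Y_{y'}$, so $Y_{y'}$ is good. ∎

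**Proposition 5.2.** *Every nonempty closed subset $Z\subset S_k$ that is stable under $\ell$-Hecke translation contains a supersingular point.*

*Proof.* Put $\mathfrak g=\mathfrak{so}(L\otimes\mathbb Q_\ell)$. The elements with bounded $G(\mathbb Q_\ell)$-orbit form a subrepresentation of $\mathfrak g$. It is proper because $L$ is isotropic, and $\mathfrak g$ is irreducible. This proves:

$(*)$ An element of $\mathfrak g$ whose $G(\mathbb Q_\ell)$-orbit lies in finitely many $\mathsf K_\ell$-orbits is zero.

We may assume that $Z$ is minimal, and we give it the reduced structure. Then $Z$ has no nonempty proper Hecke-stable open subset. The Hecke correspondences are étale and preserve $A^\sharp[p]$. So $Z$ is smooth, and $A^\sharp[p]$ has constant type on it. By (F5), some power $\mathcal L^r$ has a nowhere vanishing Hecke-invariant section $s$ on $Z$.

*Step 1: $Z$ is finite.* Let $\mathsf A_g^*$ be the minimal compactification. We use three of its properties [FC, V.2]:

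* After enlarging $r$, the bundle $\mathcal L^r$ extends to an ample line bundle on $\mathsf A_g^*$.
* Along a discrete valuation with semistable reduction, this extension is given by the invariant differentials of the semiabelian model.
* The centre of such a valuation is the moduli point of the abelian part of the reduction.

Let $\bar Z$ be the normalization of $\mathsf A^*_{g,k}$ in $Z$. It is a normal projective compactification of $Z$ on which $\mathcal L^r$ is ample.

Let $D$ be a prime divisor in $\bar Z\smallsetminus Z$, and put $a_D=\mathrm{ord}_D(s)$. An open subgroup of the inertia group at $D$ acts by $\tau\mapsto\exp(t_\ell(\tau)\nu_D)$. Here $t_\ell$ is the tame character, and we have fixed $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$ over $k$. The element $\nu_D\in\mathfrak g$ is well defined up to $\mathsf K_\ell$-conjugacy, and it is nonzero by (N). Under a finite extension of valued fields, both $a_D$ and $\nu_D$ are multiplied by the ramification index.

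Now translate the generic point of the component containing $D$ by $g\in G(\mathbb Q_\ell)$. Over a finite extension of the function field, this gives the generic point of a component of $Z$ of the same dimension, together with a valuation. The two semiabelian reductions are related by a prime-to-$p$ isogeny. So they have the same toric rank, and the moduli points of their abelian parts have the same transcendence degree. The new valuation is therefore centred at a boundary divisor $D'$.

The isogeny preserves $s$ and the lattice of invariant differentials, and it conjugates the monodromy by $g$. Hence, if $a_D\neq0$, then $a_{D'}\ne0$ and
$$g^{-1}(\nu_D/a_D)\,g\ \text{ is $\mathsf K_\ell$-conjugate to }\ \nu_{D'}/a_{D'} .$$
There are only finitely many boundary divisors, so this contradicts $(*)$. Thus every $a_D$ is zero, and $s$ trivializes an ample bundle on $\bar Z$. So $Z$ is finite.

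*Step 2: the points of $Z$ are supersingular.* Let $z\in Z$ be defined over $\mathbb F_{p^j}$, with Frobenius $\gamma\in\mathrm{SO}(L_\ell)$. The element $j^{-1}\log\gamma\in\mathfrak g$ is independent of $j$, and Hecke translation conjugates it. Since $Z$ is finite, it vanishes by $(*)$. So $\gamma$ has finite order, and a power of the Frobenius of $A_z$ is a scalar. Thus $A_z$ is supersingular. ∎

## 6. Quartics

Call a nonzero quartic form *mild* if the surface it defines in $\mathbb P^3$ has at worst RDPs.

**Lemma 6.1.** *A nonzero quartic form over $k$ that is not mild lifts to a form over $W$ that is not mild in characteristic zero.*

*Proof.* If the form factors, lift its factors.

Suppose it is irreducible and singular along an integral curve $C$. A general plane section is an integral quartic curve, so $\deg C\le3$. If $C$ is planar, then $2\deg C\le4$. So $C$ is a line, a conic or a twisted cubic. In suitable coordinates it has its standard equations, which are defined over $\mathbb Z$.

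The form lies in the square of the ideal generated by these equations. For lines and conics this holds because they are complete intersections. For the twisted cubic, the net of quadrics makes $\mathrm{Bl}_C\mathbb P^3$ a $\mathbb P^1$-bundle over $\mathbb P^2$, so a quartic singular along $C$ is a quadratic form in the three quadrics. In each case, lifting the coefficients gives a quartic that is singular along a curve.

There remains an isolated singularity that is not an RDP, with affine equation $g(X,Y,Z)$ at the origin. We use Lipman's analysis of double points, which is valid in every characteristic [Lip, §24]. A double point has type $A$ unless its quadratic part is a square, say $X^2$. It then has type $D$ unless the cubic part of $g(0,Y,Z)$ is zero or a cube, say $Y^3$. In the last case it has type $E_6$ unless the terms in $X^2,XZ^2,Z^4$ form a square $(X+aZ^2)^2$. In the coordinates $(X+aZ^2,Y,Z)$ it then has type $E_7$ or $E_8$, unless the coefficients of $YZ^3$ and $Z^5$ both vanish.

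So, after a linear change of coordinates, one of the following holds:

1. $g$ has order at least $3$ for the weights $(1,1,1)$;
2. $g$ has order at least $4$ for the weights $(2,1,1)$;
3. $g$ has order at least $6$ for the weights $(3,2,1)$ in the coordinates $(X',Y,Z)$, where $X'=X+aZ^2$.

In each case the order is at least the sum of the weights. In characteristic zero this is impossible at a smooth point or an RDP, by the discrepancy formula for a weighted blow-up. So it suffices to lift $g$ preserving its condition.

In cases 1 and 2, and in case 3 with $a=0$, the condition is the vanishing of certain coefficients, and it lifts. Otherwise lift $a$ to a unit of $W$ and consider
$$W[X,Y,Z]_{\deg\le4}\longrightarrow W[X',Y,Z]/(\text{monomials of weight}\ge6).$$
Every monomial of weight less than $6$, except $Z^5$, has degree at most $4$ in $X,Y,Z$. Moreover $Z^5\equiv-a^{-1}XZ^3$. So the map is a surjection of free $W$-modules. Its kernel therefore surjects onto the kernel of its reduction modulo $p$. ∎

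For the rest of this section let $d=2$. Let $\Delta\subset S$ be the closure of the special divisor in $S_{\mathbb Q}$ on which $\Lambda_y$ contains a Hodge class $e$ with $e^2=0$ and $e\cdot\xi=2$. For a complex point $y\notin\Delta$, the system $|\xi|$ maps $Y_y$ birationally onto a mild quartic [SD].

**Proposition 6.2.** *Every $x\in S(k)$ outside $\Delta$ lies in $U$.*

*Proof.* Let $\mathbf A$ be the affine space of quartic forms over $\mathbb Z_{(p)}$, and let $\mathbf A^{\rm sm}$ be the locus of smooth quartics. Let $\mathbf A'$ be the normalization of $\mathbf A$ in $\mathbf A^{\rm sm}\times_{\mathcal M}\mathcal M'$. The map $\mathbf A^{\rm sm}\to\mathcal M$ is smooth and lands in the smooth primitive locus. So the period map is defined on the part of $\mathbf A'$ above $\mathbf A^{\rm sm}$, and it is open there. By (F3), the pullback of $\omega$ to that part is generated by the Poincaré residue $\eta_F=\mathrm{Res}(\Omega/F)$, where $\Omega$ is the standard twisted volume form on $\mathbb P^3$.

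*Step 1: invariants give sections of powers of $\omega$.* Let $I$ be a homogeneous $\mathrm{SL}_4$-invariant on $\mathbf A$ of degree $j>0$. The tensor $I(F)\eta_F^{j}$ is unchanged by rescaling $F$ or changing coordinates. It therefore defines a section of the $j$-th power of the Hodge line on the part of $\mathcal M'$ above $S_{\mathbb Q}\smallsetminus\Delta$. By the Torelli theorem it descends to a section $s_I$ of $\omega^j$ on $S_{\mathbb Q}\smallsetminus\Delta$.

The periods of smooth quartics form an open subset of $S$. This subset meets the special fibre and is stable under $\mathsf K_0/\mathsf K$. By (F4) it contains every generic point of the special fibre, so $s_I$ has no pole at those points. By normality,
$$s_I\in H^0(S\smallsetminus\Delta,\omega^j).$$

*Step 2: cusp forms give functions on $\mathbf A'$.* Choose a section of a power of $\mathcal L$ on $\mathsf A_g^*$ that vanishes on the boundary and does not vanish at the image of $x$. Siegel cusp forms have bounded Petersson norm. By (F1) we obtain $\theta\in H^0(S,\omega^r)$, with $r>0$, which is nonzero at $x$ and has bounded Hodge norm on $S(\mathbb C)$.

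Write $\theta=P\eta_F^r$ above $\mathbf A^{\rm sm}$. At complex points,
$$|P|\le \mathrm{const}\cdot\Big(\int_{\{F=0\}}|\eta_F\wedge\bar\eta_F|\Big)^{-r/2}.$$
Let $F$ tend to a reduced form $F_0$. By Fatou's lemma, the lower limit of the integral is at least the corresponding integral over the smooth locus of $\{F_0=0\}$. This is positive. It is infinite if $F_0$ is not mild, because $\eta_{F_0}$ then has a pole on a resolution.

So $P$ is locally bounded near points above reduced forms. Nonreduced forms have codimension at least two, and $P$ is regular at the generic points of the special fibre. Hence $P$ is regular on the normal scheme $\mathbf A'$.

The estimate also shows that $P$ vanishes at all complex points above reduced forms that are not mild. A nonreduced form is a limit of reduced reducible forms, and $\mathbf A'\to\mathbf A$ is open. So $P$ vanishes above every complex form that is not mild.

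*Step 3: a semistable equation has mild reduction.* The lifts of $x$ are Zariski dense in a component of $S_W$. So we can choose a lift $y$ for which $Y_y$ is a smooth quartic. By semistable reduction in geometric invariant theory [Se], it has an equation $F\in\mathbf A(\bar W)$ such that $I(F)$ is a unit for some invariant $I$ as in Step 1. The pair $(F,y)$ gives a point $\alpha\in\mathbf A'(\bar W)$.

Let $\varepsilon$ generate $y^*\omega$ over $\bar W$, and write $\eta_F=c\,\varepsilon$. Since $x\notin\Delta$, Step 1 gives $I(F)c^j\in\bar W$. Hence $c\in\bar W$. Since $\theta(x)\ne0$, the product $P(\alpha)c^r$ is a unit. Both factors are integral, so $P(\alpha)$ is a unit.

Suppose the reduction $\bar F$ is not mild. By Lemma 6.1 it has a lift $F'$ that is not mild. By (O), $F'$ lifts to a point $\alpha'\in\mathbf A'(\bar W)$ with the same reduction as $\alpha$. Then $P(\alpha')$ is a unit, whereas Step 2 gives $P(\alpha')=0$.

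So $\bar F$ is mild. By Artin's simultaneous resolution [Ar], $Y_y$ is good. Proposition 3.3 gives $x\in U$. ∎

## 7. Supersingular points

In the next lemma, "integral" refers to the bilinear form, and lattices may be odd.

**Lemma 7.1.** *Let $M$ be a positive definite integral lattice of rank $21$ that is unimodular outside a finite set of primes $\Sigma$. Suppose $M\otimes\mathbb Q_2$ contains a unimodular lattice. Then $V=M\otimes\mathbb Q$ contains a lattice $M'$ that equals $M$ at the primes of $\Sigma$, is unimodular elsewhere, and has no vector of norm $1$.*

*Proof.* We first check that the maximal integral lattices of $V$ form one genus. At odd primes this is [OM, 91:2]. At $2$, let $E$ be unimodular and let $J$ be integral. Then $J+(E\cap J^\vee)$ is self-dual, so maximal integral lattices are unimodular. They are odd because the rank is odd. Hence they are isometric [OM, 93:16].

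A positive definite rational space of dimension at least four represents $1$. So $V\cong\langle1\rangle^{18}\oplus V_3$ with $\dim V_3=3$. Write a maximal integral lattice of $V_3$ as $\langle1\rangle^{r}\oplus M_0$, where $M_0$ has no vector of norm $1$.

In each of the ranks $18,19,20,21$ there is a positive definite unimodular lattice with no vector of norm $1$ [CS, Chapter 16, Table 16.7]. Let $E'$ be one of rank $18+r$. It is rationally isometric to $\langle1\rangle^{18+r}$. So $M_1=E'\oplus M_0$ is a maximal integral lattice in $V$ with no vector of norm $1$.

The lattice $M$ lies in some maximal integral lattice, which is in the genus of $M_1$. By weak approximation for $\mathrm{SO}(V)$, we may move $M_1$ so that it contains $M$ at every prime of $\Sigma$. Let $M'\subset M_1$ be the lattice equal to $M$ at $\Sigma$ and to $M_1$ elsewhere. ∎

For a supersingular $x\in S(k)$, put $V(x)=\lambda^\perp\subset\tilde L(x)\otimes\mathbb Q$. By (F2) it is positive definite of dimension $21$.

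**Proposition 7.2.** *If $d=2$, every supersingular $x\in S(k)$ lies in $U$.*

*Proof.* Put
$$M(x)=V(x)\cap\big(\tilde L(x)+\mathbb Z\,\lambda/2\big).$$
This lattice is integral because $(\lambda/2,\lambda/2)=m$ is an integer. At each prime $\ell\neq p$ it is isometric to the completion of
$$L+\mathbb Z\,v_1/2=E_8^2\oplus\mathbb U^2\oplus\langle1\rangle,$$
which is unimodular of determinant $1$. If $p=2$, then $V(x)\cong\langle1\rangle^{21}$ at infinity and at all odd primes, hence also at $2$ by the product formula. So Lemma 7.1 applies to $M(x)$ for every $p$.

The resulting lattice $M'$ equals $M(x')$ for a point $x'$ obtained from $x$ by Hecke translations at finitely many primes outside $\Sigma$.

Suppose $x'\in\Delta$. Then $x'$ has a lift with a Hodge class $e$ satisfying $e^2=0$ and $e\cdot\xi=2$. The class $w=e-\xi/2$ is orthogonal to $\xi$ and has $(w,w)=1$. It lies in the coset $v_1/2+L$, because $(v_1+\xi)/2\in\Lambda$. Since $(v_1-\lambda)/2=2v_2$, the class $w-\lambda/2$ is integral in $\tilde L$, so it is a special endomorphism. Specializing gives a vector of norm $1$ in $M(x')$, a contradiction.

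Hence $x'\in U$ by Proposition 6.2, and $x\in U$ by Proposition 5.1. ∎

**Lemma 7.3.** *For any $d$ and any supersingular $x\in S(k)$, the lattice $T=\tilde L(x)\otimes\mathbb Z_p$ contains a vector of norm $-4$.*

*Proof.* The structure of $T$ is as in [Og, §3]; we give an argument that includes $p=2$. Put $H=\tilde L_{{\rm cris},x}$, an even self-dual lattice. By (F2),
$$T\otimes W=\bigcap_{j\ge0}\varphi^jH,\qquad T^\vee\otimes W=\sum_{j\ge0}\varphi^jH .$$
The operator $p\varphi$ has all Newton slopes equal to $1$ and exactly one Hodge slope equal to $0$. Katz's sharp slope estimate [Ka, 1.5.1] then says that $(p\varphi)^j$ is divisible by $p^{j-1}$. In other words, $p\varphi^jH\subset H$ for all $j\geq 0$.

So the $\varphi$-stable lattice $pT^\vee\otimes W$ lies in $H$, and hence $pT^\vee\subset T$. Each $\varphi^jH$ is even, so $p(z,z)\in2\mathbb Z_p$ for all $z\in T^\vee$. Therefore
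$$T=T_0\oplus T_1(p)$$
with $T_0$ and $T_1$ even and unimodular. The rank of $T_1$ is twice the length of $H/(T\otimes W)$. It is positive because $\varphi H\ne H$.

If $p=2$, then $T_1$ represents $-2$, as every nonzero even unimodular $\mathbb Z_2$-lattice does. So $T$ represents $-4$.

If $p$ is odd and $T_0\ne0$, then $T_0$ has rank at least two and represents every unit.

Finally, suppose $p$ is odd and $T_0=0$. The spaces $\tilde L(x)_{\mathbb Q}$ and $\tilde L_{\mathbb Q}$ are isometric at all $\ell\ne p$, so they have the same determinant. This forces $T_1\cong\mathbb U^{11}\otimes\mathbb Z_p$, and the two spaces are then isometric at $p$ as well. But the signatures $(22,0)$ and $(20,2)$ have opposite Hasse invariants. This contradicts the product formula. ∎

**Proposition 7.4.** *For every $d$, every supersingular $x\in S(k)$ lies in $U$.*

*Proof.* Consider the space $V(x)\oplus\mathbb Q\xi$ with $(\xi,\xi)=-2d$. At $\ell\ne p$ it is $\Lambda_{\ell,x}\otimes\mathbb Q$. At $p$, identify it with $T\otimes\mathbb Q$ by $\xi\mapsto u\lambda$, as in (2.1). Let $J$ be the lattice whose completions are $\Lambda_{\ell,x}$ for $\ell\ne p$ and $T$ at $p$.

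The lattice $J$ is indefinite of rank $22$. It represents $-4$ at every prime: by Lemma 7.3 at $p$, and because it contains a hyperbolic plane elsewhere. By strong approximation [Ca, Chapter 9, Theorem 1.5], there is $h\in J\smallsetminus\mathbb Q\xi$ with $(h,h)=-4$. Write $h=f+c\xi$ with $0\ne f\in V(x)$ and $c\in\mathbb Q$.

Choose $c'\in\mathbb Q$ with $c'-cu\in\mathbb Z_p$. Then $\tilde f=f+c'\lambda$ lies in $\tilde L(x)\otimes\mathbb Z_{(p)}$. By Proposition 4.1, $x$ has a lift $y$ to which a prime-to-$p$ multiple of $\tilde f$ extends.

On this lift, $h=f+c\xi$ is a rational Hodge class of $\Lambda_y$. It is integral at each $\ell\neq p$ by the definition of $J$. It is integral at $p$ because
$$\iota(h)=\tilde f+(cu-c')\lambda\in\tilde L_{p,y}.$$
So $Y_y$ has a divisor class of self-intersection $4$. Such a class is primitive, and it becomes nef after a change of sign and reflections. Hence $Y_y\cong Y_{y_2}$ for a complex point $y_2$ of the Shimura variety with $d=2$.

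The Galois representations attached to $y$ and $y_2$ agree on an open subgroup, since both are the cohomology of this surface. By (N), $y_2$ extends to a $\bar W$-point. By Lemma 3.1(1), its reduction is supersingular. Propositions 7.2 and 3.3 show that $Y_{y_2}$ is good. So $Y_y$ is good, and $x\in U$ by Proposition 3.3. ∎

## 8. Proofs of the main results

**Theorem 8.1.** *For every $p$ and every $d$, the period map $\pi:N\to S$ is surjective. Two geometric points of $N$ with the same image carry isomorphic K3 surfaces.*

*Proof.* The set $S_k\smallsetminus U_k$ is closed by Theorem 3.2 and Hecke-stable by Proposition 5.1. It contains no supersingular point by Proposition 7.4. So it is empty by Proposition 5.2.

In characteristic zero, the second assertion is the Torelli theorem. In general, the projection $N\times_SN\to N$ is open, so every point of $N\times_SN$ is a specialization of a point of characteristic zero. Realize this specialization by a complete discrete valuation ring with algebraically closed residue field. After a finite extension, we obtain two smooth proper models of the same K3 surface. Their special fibres are isomorphic by (F6). ∎

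*Proof of Theorem A.* Necessity follows from smooth and proper base change. For sufficiency we freely replace $K$ by finite extensions.

Choose a primitive ample class on $X$, of degree $2d$. The resulting point of $\mathcal M$ lifts to some $n\in N(K)$. By (N), $\pi(n)$ extends to a point $y\in S(\mathcal O_K)$. By Theorem 8.1 and (O), $y$ lifts to a point $n'\in N(\mathcal O_K)$.

The family over $n'$ is smooth and proper. Its generic fibre has the same period point as $X$. By Theorem 8.1 it is isomorphic to $X$ over a finite extension. ∎

*Proof of Corollary B.* (1) Suppose the cohomology is unramified. By Theorem A, $X$ has a smooth model over a finite extension. So $X$ satisfies Assumption $(\star)$ of [LM], namely the potential existence of a semistable model with trivial canonical bundle. Under that assumption, [LM, Theorem 1.3] gives good reduction over a finite unramified extension. The converse is base change.

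(2) Necessity is the crystalline comparison theorem. Conversely, suppose $H^2(X_{\bar K},\mathbb Q_p)$ is potentially crystalline, and let $A$ be the Kuga–Satake variety of $X$. As in Lemma 3.1, $\mathrm{End}(V_pA)$ is a sum of copies of the Clifford algebra of $H^2(X_{\bar K},\mathbb Q_p(1))$. So it is potentially crystalline. The monodromy operator of the potentially semistable representation $V_pA$ is therefore both scalar and nilpotent, hence zero. Thus $A$ has potentially good reduction, by [Ki, Corollary 2.2.6] and Grothendieck's criterion (SGA 7, IX, §5). Now apply Theorem A.

(3) The Kuga–Satake variety of such a surface has complex multiplication, so it has potentially good reduction everywhere by Serre–Tate. Now apply Theorem A. ∎

## References

[AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).

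[Ar] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974).

[BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral p-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).

[BY] D. Bragg, Z. Yang, *Twisted derived equivalences and isogenies between K3 surfaces in positive characteristic*, arXiv:2102.01193.

[Ca] J. W. S. Cassels, *Rational Quadratic Forms*, Academic Press, 1978.

[Ch] C.-L. Chai, *Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli*, Invent. Math. 121 (1995).

[CLL] B. Chiarellotto, C. Lazda, C. Liedtke, *A Néron–Ogg–Shafarevich criterion for K3 surfaces*, arXiv:1701.02945; *Good reduction of K3 surfaces in equicharacteristic p*, arXiv:1902.02630.

[CS] J. Conway, N. Sloane, *Sphere Packings, Lattices and Groups*, 3rd ed., Springer, 1999.

[De] P. Deligne, *Relèvement des surfaces K3 en caractéristique nulle*, Lecture Notes in Math. 868 (1981).

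[DvH] M. D'Addezio, P. van Hoften, *Hecke orbits on Shimura varieties of Hodge type*, arXiv:2205.10344.

[FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.

[HM] B. Howard, K. Madapusi Pera, *Arithmetic of Borcherds products*, arXiv:1710.00347.

[Hu] D. Huybrechts, *Motives of isogenous K3 surfaces*, Comment. Math. Helv. 94 (2019).

[IIK] K. Ito, T. Ito, T. Koshikawa, *CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture*, arXiv:1809.09604.

[Ja] J. Jang, *Néron–Severi group preserving lifting of K3 surfaces and applications*, arXiv preprint, 2013.

[Ka] N. Katz, *Slope filtration of F-crystals*, Astérisque 63 (1979).

[Ki] M. Kisin, *Crystalline representations and F-crystals*, Progr. Math. 253 (2006).

[KM] W. Kim, K. Madapusi Pera, *2-adic integral canonical models*, Forum Math. Sigma 4 (2016); erratum by K. Madapusi Pera, ibid. 8 (2020).

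[La] A. Langer, *Moduli spaces of sheaves in mixed characteristic*, Duke Math. J. 124 (2004).

[Li] M. Lieblich, *Moduli of twisted sheaves*, Duke Math. J. 138 (2007).

[LiM] M. Lieblich, D. Maulik, *A note on the cone conjecture for K3 surfaces in positive characteristic*, arXiv:1102.3377.

[Lip] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969).

[LM] C. Liedtke, Y. Matsumoto, *Good reduction of K3 surfaces*, arXiv:1411.4797.

[Lo] E. Looijenga, *Compactifications defined by arrangements II*, Duke Math. J. 119 (2003).

[Mat] Y. Matsumoto, *Good reduction criterion for K3 surfaces*, arXiv:1401.1261.

[Mau] D. Maulik, *Supersingular K3 surfaces for large primes*, arXiv:1203.2889.

[MP1] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).

[MP2] K. Madapusi Pera, *Integral canonical models for Spin Shimura varieties*, Compos. Math. 152 (2016).

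[MP3] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. ÉNS 52 (2019).

[NO] N. Nygaard, A. Ogus, *Tate's conjecture for K3 surfaces of finite height*, Ann. of Math. 122 (1985).

[Og] A. Ogus, *Supersingular K3 crystals*, Astérisque 64 (1979).

[OM] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.

[Oo] F. Oort, *A stratification of a moduli space of abelian varieties*, Progr. Math. 195 (2001).

[SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).

[Se] C. S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).

[Yo] K. Yoshioka, *Moduli spaces of twisted sheaves on a projective variety*, Adv. Stud. Pure Math. 45 (2006).
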